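\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf 1}
\newcommand{\curl}{\nabla\times}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Self-similar solutions of 2d incompressible Euler\\ for all homogeneous vorticity measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct self-similar weak solutions of the 2d incompressible Euler equations for every homogeneous initial vorticity that is a Radon measure, and for every similarity exponent $\mu>\frac12$. No symmetry, smallness or sign condition is needed. If the data are finitely many straight vortex sheets, as in Kaden's problem, the vorticity stays on as many locally rectifiable curves.
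\end{abstract}

\section{Introduction}

\subsection{Motivation}

We study the Euler equations in the plane,
\begin{equation}\label{euler}
v_t+\nabla\cdot(v\otimes v)+\nabla\pi=0,\qquad \nabla\cdot v=0,
\end{equation}
with vorticity $\omega=\curl v$. A solution is \emph{self-similar} if
\begin{equation}\label{ansatz}
v(x,t)=t^{\mu-1}U(t^{-\mu}x),\qquad \omega(x,t)=t^{-1}\Omega(t^{-\mu}x).
\end{equation}
Its initial vorticity has the form $r^{-1/\mu}g(\theta)$ in polar coordinates. In the classical examples $g$ is a sum of Dirac masses, so that the flow starts from straight vortex sheets. Kaden's problem \cite{Ka} has one sheet and $\mu=\frac23$. Pullin \cite{Pu} computed flows with two sheets and observed non-uniqueness. The basic question is for which $\mu$ and $g$ a self-similar solution exists.

There are answers in two regimes. The first is organized around the radial vortex $g=\text{const}$. Elling \cite{E13} constructed algebraic spiral solutions when $g$ is $\frac{2\pi}N$-periodic with $N$ large, and close to a nonzero constant in the Wiener algebra. He showed that they are weak solutions across the origin if $\mu>\frac23$, and later admitted $g$ of mixed sign \cite{E16}. Shao, Wei and Zhang \cite{SWZ1} reached all $N\ge2$ and $\mu>\frac12$, for measures $g$ whose deviation from the mean $\bar g$ is at most $\eps N^{1/2}|\bar g|$. Choi \cite{Ch25} removed the symmetry for $\mu>1$, again near a constant. Spiral vortex sheets with a large number of equal branches are constructed in \cite{E12,SWZ2}.

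The second regime is that of large data with $\frac12<\mu<1$. Choi \cite{Ch26} treated initial velocities that are $C^1$ on the circle, and Hou, Qin, Song and Zhang \cite{HQSZ} treated all $g\in L^{2\mu}$. Both proofs rest on the conserved $L^{2\mu,\infty}$ norm of the vorticity. That norm is infinite unless $g\in L^{2\mu}$, so vortex sheets are excluded. Both works also leave out $\mu\ge1$, where the velocity does not decay; this includes the acoustic scaling $\mu=1$.

The general theory of weak solutions does not close the gap. Delort's theorem \cite{De} needs a sign condition. Li \cite{Li} has recently removed it by convex integration, for compactly supported vorticity, but those solutions are not self-similar and do not retain sheets. In this paper we settle the existence question for all $\mu>\frac12$ and all measures $g$.

\subsection{Main result}

We identify $\R^2$ with $\mathbb C$ and write $B_R$ for the open disc of radius $R$ about $0$. Let $\mu>\frac12$ and $\alpha=1/\mu\in(0,2)$. For a finite signed measure $g$ on $\T=\R/2\pi\mathbb Z$ let $\omega_0$ be the measure $r^{1-\alpha}\,dr\,g(d\theta)$, and put
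\[
\xi=0\quad\text{if }\mu\ne1,\qquad \xi=\frac i{2\pi}\int_\T e^{i\theta}g(d\theta)\quad\text{if }\mu=1.
\]
An \emph{initial velocity} for $g$ is a divergence-free $v_0\in L^1_\loc$ with $\curl v_0=\omega_0$ and
\begin{equation}\label{hom}
v_0(Rx)=R^{1-\alpha}v_0(x)+\xi\log R\qquad(R>0).
\end{equation}
There always is one (Sections \ref{s:init} and \ref{s:variety}). The difference of two is harmonic and homogeneous of degree $1-\alpha$. Hence $v_0$ is unique if $\mu\neq1$, and unique up to a constant if $\mu=1$.

A \emph{weak solution} is a divergence-free $v\in C((0,\infty);L^2_\loc)$ with $\iint v\cdot w_t+v\otimes v:\nabla w=0$ for all divergence-free $w\in C_c^\infty(\R^2\times(0,\infty))$.

\begin{theorem}\label{t1}
Let $\mu\in(\frac12,\infty)$, let $g$ be any finite signed measure on $\T$, and let $v_0$ be an initial velocity for $g$. Then \eqref{euler} has a self-similar weak solution $v$ with the following properties.
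\begin{enumerate}
\item $v(t)+\xi\log t\to v_0$ in $L^2_\loc$ as $t\searrow0$. In particular, if $v_0$ is homogeneous, then $v\in C([0,\infty);L^2_\loc)$ solves the initial-value problem with $v(0)=v_0$.
\item $\omega(t)$ is a Radon measure with $|\omega(t)|(B_R)\le C(R+t^\mu)^{2-\alpha}$, and $\omega(t)\to\omega_0$ vaguely as $t\searrow0$. If $g\ge0$, then $\omega\ge0$.
\item If $\omega_0\in L^q_\loc$ for some $q\in[1,\infty)$, then $\omega\in C([0,\infty);L^q_\loc)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t2}
Let $g=\sum_{j=1}^Nc_j\delta_{\theta_j}$ with $N\ge1$, distinct $\theta_j$ and $c_j\ne0$. Then the solution in Theorem \ref{t1} can be chosen so that
\begin{equation}\label{sheet}
\int\phi\,d\Omega=\sum_{j=1}^Nc_j\int_0^\infty\phi(z_j(r))\,r^{1-\alpha}\,dr\qquad(\phi\in C_c(\R^2)).
\end{equation}
Here $z_j(r)/r\to e^{i\theta_j}$ as $r\to\infty$, and there are $r_j\ge0$ such that $z_j$ is in $H^1_\loc(r_j,\infty)$ and constant on $(0,r_j)$. If all $c_j$ have the same sign, then $r_j=0$ and $z_j$ is not constant on any interval.
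\end{theorem}

\begin{remark}
Theorem \ref{t1} covers every divergence-free field that is homogeneous of degree $1-\alpha$ and whose vorticity is a Radon measure. The range of $\mu$ is sharp: for $0<\mu\le\frac12$ no nonzero field of that degree is in $L^2_\loc$.
\end{remark}

\begin{remark}
The case $\xi\ne0$ includes the single sheet with $\mu=1$, whose velocity integral diverges, as noted in \cite{E13}. The term $\xi\log t$ cannot be avoided. A limit of a self-similar $v(t)$ would be homogeneous, so its difference $w$ from $v_0$ would be harmonic with $w(Rx)=w(x)-\xi\log R$, which is absurd at $x=0$. The term is only an acceleration of the frame: $v(x-\xi(t\log t-t),t)+\xi\log t$ is a weak solution with initial value $v_0$.
\end{remark}

\begin{remark}
What we extend is the existence statement of \cite{E13}, not its description of the flow as a classical solution with algebraic spirals. Such a description cannot hold for all self-similar solutions. The flat sheet $g=\delta_0+\delta_\pi$, $\mu=1$, is a steady solution without roll-up, and \cite{CC} contains solutions with several sinks. We make no uniqueness claim.
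\end{remark}

\begin{remark}
Theorem \ref{t2} applies to the data of Kaden and of Pullin. We do not prove that the curves $z_j$ are simple or smooth, that they roll up, or that they satisfy the Birkhoff--Rott equation pointwise (see \cite{LLS} for its relation to weak solutions). These questions remain open for Kaden's problem.
\end{remark}

\subsection{Overview}

We smooth the Biot--Savart kernel in similarity variables, transport $\omega_0$ by the resulting flow, and look for a fixed point. This is the scheme of \cite{HQSZ}. There, conservation of the distribution function supplies both the invariant set and the energy bound. For measures it supplies neither, and two new estimates take its place.

The main one is in Section \ref{s:stream}. The velocity induced by a measure is unbounded, so a thin jet might carry much vorticity inward from far away. But a pseudo-streamline does not cross itself. Stokes' theorem therefore bounds the circulation and the flux along it by the total variation of the vorticity, and an exact identity turns this into a bound on how early it can arrive. In Section \ref{s:exist} we obtain a bound on the local mass of $|\Omega|$, and with it the fixed point.

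The second estimate, in Section \ref{s:energy}, is a Rellich-type identity on a disc near whose boundary there is little vorticity. It bounds the local energy by the mass, and also gives the strong convergence to the initial data.

In Section \ref{s:euler} we pass to the limit using the symmetrization of Delort \cite{De} and Schochet \cite{Sc}. No sign condition is needed because the profile equation is stationary: concentrations cancel, as DiPerna and Majda \cite{DM} found for steady flows. Section \ref{s:variety} removes a normalization, and Section \ref{s:sheets} treats vortex sheets.

\section{Preliminaries}

\subsection{Notation}

We write $y^\perp=iy$, $\nabla^\perp=(-\partial_2,\partial_1)$, $B=B_1$ and $\gamma=2\mu-1=\mu(2-\alpha)$. Measures converge \emph{vaguely} if they converge against $C_c$ functions. Unless stated otherwise, constants in $\lesssim$ depend only on $\mu$ and on fixed cutoff functions. For $R>0$ define
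\[
\int\phi\,d\Omega^R=R^{\alpha-2}\int\phi(y/R)\,d\Omega(y),\qquad U^R(x)=R^{\alpha-1}U(Rx).
\]
Then $\omega_0^R=\omega_0$, and \eqref{ansatz} says that $v(t)=U^R$ and $\omega(t)=\Omega^R$ with $R=t^{-\mu}$.

A \emph{crosscut} of a Jordan domain $\Sigma$ is a simple arc that joins two boundary points through the interior. Together with an arc of $\partial\Sigma$ it bounds a subdomain. So if $\partial\Sigma$ and the crosscut $\sigma$ are piecewise smooth, Stokes' theorem gives, for any 1-form $a$ that is smooth on $\overline\Sigma$,
\begin{equation}\label{stokes}
\Big|\int_\sigma a\Big|\le\int_\Sigma|da|+\int_{\partial\Sigma}|a|.
\end{equation}

\subsection{Kernels}

Fix a radial $b\in C_c^\infty(B)$ with $0\le b\le1$, $b(0)=1$ and Fourier transform $\hat b\ge0$. (Take a multiple of the convolution square of a radial bump function.) Let $b_s(y)=b(y/s)$ and $K(y)=y^\perp/(2\pi|y|^2)$. For $\eps\ge0$ put
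\[
G_\eps(y)=\frac1{2\pi}\Big(\log|y|+\int_0^\eps b_s(y)\frac{ds}s\Big),\qquad K_\eps=\nabla^\perp G_\eps=(1-b_\eps)K,
\]
with $K_0=K$. For $\eps>0$ these kernels are smooth and agree with $G_0$ and $K$ outside $B_\eps$. They satisfy
\begin{equation}\label{kernel}
|K_\eps|\lesssim(|y|+\eps)^{-1},\quad|\nabla K_\eps|\lesssim(|y|+\eps)^{-2},\quad\|\Delta G_\eps\|_{L^1}\lesssim1,\quad\|K_\eps-K\|_{L^1}\lesssim\eps.
\end{equation}

\subsection{Measures and velocities}

Let $m=|\omega_0|(B)$ and $A=16m$. Until Section \ref{s:variety} we assume that $A\le1$ is small, depending only on $\mu$. Define
\[
\M=\{\Omega\text{ signed Radon measure}:\ |\Omega|(B_R)\le AR^{2-\alpha}\text{ for all }R\ge1\}.
\]
This set is convex, and it is compact and metrizable in the vague topology. It contains $\omega_0$, and $\Omega\in\M$ implies $\Omega^R\in\M$ for $R\ge1$.

Let $k=0$ if $\alpha>1$, and $k(y')=K_1(-y')$ if $\alpha\le1$. For $\Omega\in\M$ and $0\le\eps\le1$ set
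\[
U_\eps[\Omega](y)=\int\big(K_\eps(y-y')-k(y')\big)\,d\Omega(y').
\]
This field is divergence-free, with curl $\Delta G_\eps*\Omega$. For $\eps=0$ its curl is $\Omega$.

\begin{lemma}\label{l:vel}
For $R\ge1$ we have, on $B_R$,
\begin{equation}\label{split}
U_\eps[\Omega]=K_\eps*(\one_{B_{2R}}\Omega)+W,\qquad|W|+R|\nabla W|\lesssim AR^{1-\alpha/2}.
\end{equation}
If $\Omega_n\to\Omega$ in $\M$, then $U_\eps[\Omega_n]\to U_\eps[\Omega]$ in $C^1_\loc$ for each $\eps>0$, and $U_{\eps_n}[\Omega_n]\to U_0[\Omega]$ in $L^1_\loc$ whenever $\eps_n\to0$ (we allow $\eps_n=0$).
\end{lemma}

\begin{proof}
Let $|y|<R$ and $|y'|\ge2R$. The integrand is $O(|y'|^{-1})$ if $\alpha>1$ and $O(R|y'|^{-2})$ if $\alpha\le1$. Its $y$-gradient is $O(|y'|^{-2})$. Summing over dyadic annuli, these $y'$ contribute $O(AR^{1-\alpha})$ to $|W|+R|\nabla W|$. The rest of $W$ is the constant $-\int_{B_{2R}}k\,d\Omega$. It vanishes if $\alpha>1$, and is $O(AR^{1-\alpha}(1+\log R))$ otherwise. This proves \eqref{split}.

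The same bounds show that, for $y$ in a fixed disc, the tails in $y'$ are small uniformly on $\M$. Convergence for fixed $\eps>0$ follows because the integrand is smooth. The last claim then follows from $\|K_\eps-K\|_{L^1}\lesssim\eps$.
\end{proof}

\subsection{Symmetrization}

For a vector field $F\in C_c^1$ let
\[
H^\eps_F(y,y')=\tfrac12\big[(F(y)-F(y'))\cdot K_\eps(y-y')-F(y)\cdot k(y')-F(y')\cdot k(y)\big].
\]
This function is bounded uniformly in $\eps$, and vanishes unless $y$ or $y'$ is in the support of $F$. For $|y'|$ large it equals $\frac12F(y)\cdot(K(y-y')-k(y'))$, so its tails are uniformly small on $\M$. Since $K_\eps$ is odd,
\begin{equation}\label{sym}
\int F\cdot U_\eps[\Omega]\,d\Omega=\iint H_F^\eps\,d\Omega\,d\Omega\qquad(\eps>0).
\end{equation}
If we symmetrize only the first term of \eqref{split}, we get, for $R\ge1$ and $F\in C_c^1(B_R)$,
\begin{equation}\label{symbound}
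\Big|\int F\cdot U_\eps[\Omega]\,d\Omega\Big|\lesssim(\|F\|_\infty+R\|\nabla F\|_\infty)\,R^{3-3\alpha/2}.
\end{equation}

\section{Equations}

\subsection{Self-similarity}

Let $U\in L^2_\loc$ be divergence-free, with $\Omega=\curl U$ a Radon measure. Suppose that
\begin{equation}\label{profile}
\int(\gamma\phi+\mu y\cdot\nabla\phi)\,d\Omega=-\int U\otimes U:\nabla\nabla^\perp\phi\,dy\qquad(\phi\in C_c^\infty).
\end{equation}
With $\phi_R=\phi(\cdot/R)$ we have
\begin{equation}\label{dR}
\mu R\,\frac d{dR}\int\phi\,d\Omega^R=-R^{\alpha-2}\int(\gamma\phi_R+\mu y\cdot\nabla\phi_R)\,d\Omega.
\end{equation}
Taking $R=t^{-\mu}$, we see that \eqref{ansatz} satisfies $\frac d{dt}\int v\cdot w=\int v\otimes v:\nabla w$ for $w=\nabla^\perp\phi$. Every divergence-free test field has this form, so $v$ is a weak solution.

Formally, \eqref{profile} says that $\int(U-\mu y)\cdot\nabla\phi\,d\Omega=\gamma\int\phi\,d\Omega$. As in \cite{E13}, we call the integral curves of $U-\mu y$ \emph{pseudo-streamlines}.

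\subsection{Regularization}

Let $0<\eps\le\frac12$ and $L=1/\eps$. Fix $\chi\in C_c^\infty(B)$ with $\chi=1$ on $B_{1/2}$, and let $\chi_L=\chi(\cdot/L)$. For $\Omega\in\M$ write $U_\eps[\Omega]=\nabla^\perp\Psi$ with $\Psi(0)=0$, and put
\[
V=V_\eps[\Omega]=\nabla^\perp(\chi_L\Psi).
\]
This field is smooth, divergence-free and supported in $B_L$. It equals $U_\eps[\Omega]$ on $B_{L/2}$.

\begin{lemma}\label{l:cut}
For all $R\ge1$,
\begin{equation}\label{Vbound}
\int_{B_R}|V|\lesssim AR^{3-\alpha/2},\qquad\int_{B_R}|\curl V|\lesssim AR^{2-\alpha/2},
\end{equation}
and \eqref{symbound} holds with $V$ in place of $U_\eps[\Omega]$.
\end{lemma}

\begin{proof}
For $U_\eps[\Omega]$ the bounds \eqref{Vbound} follow from \eqref{kernel} and \eqref{split}. So we may assume $R>L/2$. The oscillation of $G_\eps$ on $B_{3L}$ is $O(\log L)$. Hence \eqref{split} with radius $L$ gives $|\Psi|\lesssim AL^{2-\alpha/2}$ on $B_L$. Now \eqref{Vbound} follows from $V=\chi_LU_\eps[\Omega]+\Psi\nabla^\perp\chi_L$. For the last claim, apply \eqref{symbound} to $\chi_LF$ with radius $L$, and estimate the term $\Psi\nabla^\perp\chi_L$ by its supremum.
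\end{proof}

\subsection{Pseudo-streamline coordinates}

Let $V$ be any smooth divergence-free field supported in $B_L$, and let $\Phi_s$ be the flow of $Z=V-\mu y$. For $x\ne0$ define
\[
Y(x)=\Phi_s(e^{\mu s}x)\qquad\text{for any $s$ with }e^{\mu s}|x|\ge L.
\]
This does not depend on $s$, because $Z=-\mu y$ outside $B_L$. The map $Y$ is smooth and injective, and it preserves area since $\nabla\cdot Z=-2\mu$. It is the identity outside $B_L$ and maps $B_L\setminus\{0\}$ into $B_L$. Moreover
\[
\Phi_s(Y(x))=Y(e^{-\mu s}x).
\]
Thus $s\mapsto Y(e^{-\mu s}x)$ is the pseudo-streamline that comes from infinity in the direction of $x$, and it is a simple curve.

The push-forward $Y_\#\omega_0$ satisfies $\int\phi\circ\Phi_s\,dY_\#\omega_0=e^{\gamma s}\int\phi\,dY_\#\omega_0$, by homogeneity of $\omega_0$. Differentiating at $s=0$ gives
\begin{equation}\label{transport}
\int Z\cdot\nabla\phi\,dY_\#\omega_0=\gamma\int\phi\,dY_\#\omega_0\qquad(\phi\in C_c^1).
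\end{equation}

\section{Pseudo-streamline estimates}\label{s:stream}

For $V$ and $Y$ as above let
\[
D(R)=\int_{|y|>R}\Big(\frac{|\curl V|}{|y|^2}+\frac{|V|}{|y|^3}\Big)dy.
\]
The next lemma controls \emph{every} pseudo-streamline, although it assumes no pointwise bound on $V$.

\begin{lemma}\label{l:key}
Let $R>0$, $0<\eta\le1$ and $D(R)\le\mu\eta^2/40$.
\begin{enumerate}
\item[(a)] If $|x|\ge(1+3\eta)R$, then $|Y(x)|>R$ and $|\arg(Y(x)/x)|<2\eta$.
\item[(b)] If $|Y(x)|\le R$, then $|Y(\lambda x)|\le(1+3\eta)R$ for all $\lambda\in(0,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $D=D(R)$. By averaging there are radii
\[
\rho_1\in[R,(1+\eta)R],\qquad\rho_2\in[(1+2\eta)R,(1+3\eta)R]
\]
such that the integral of $|V||y|^{-2}$ over each circle $|y|=\rho_j$ is at most $4D/\eta$. Likewise, for any direction $\theta$ there is $\beta\in[\eta,2\eta]$ such that its integral over the two rays $\arg y=\theta\pm\beta$, $|y|>R$, is at most $D/\eta$. We use the Jordan domain
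\[
\Sigma=\{\rho_1<|y|<\rho,\ |\arg y-\theta|<\beta\},
\]
where either $\rho=\rho_2$ or $\rho>\max(L,4R)$.

Regard $V$ as complex-valued and let $a=V|y|^{-2}d\bar y$. Since $\nabla\cdot V=0$, the Wirtinger derivative of $V$ is $\partial_yV=\frac i2\curl V$. Therefore
\[
|da|=2\big|\partial_y(V|y|^{-2})\big|\,dy_1dy_2\le\Big(\frac{|\curl V|}{|y|^2}+\frac{2|V|}{|y|^3}\Big)dy_1dy_2.
\]
By \eqref{stokes}, for every crosscut $\sigma$ of $\Sigma$ the integral $I=\int_\sigma a$ satisfies
\begin{equation}\label{I}
|I|\le2D+9D/\eta<\mu\eta/3.
\end{equation}

Suppose that the crosscut is a piece $\sigma:[s_0,s_1]\to\overline\Sigma$ of a pseudo-streamline. From $\dot\sigma=V-\mu\sigma$ we get $V\overline{\dot\sigma}=|V|^2-\mu V\bar\sigma$, and so
\[
\mu\frac d{ds}(\log\sigma+\mu s)=\frac{\mu V\bar\sigma}{|\sigma|^2}=\frac{|V|^2-V\overline{\dot\sigma}}{|\sigma|^2}.
\]
Integrating, with a continuous branch of the logarithm on $\overline\Sigma$, we obtain
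\begin{equation}\label{identity}
\mu\Big[\log\sigma+\mu s\Big]_{s_0}^{s_1}=\int_{s_0}^{s_1}\frac{|V|^2}{|\sigma|^2}\,ds-I.
\end{equation}
The integral on the right is not controlled, but it is real and nonnegative. By \eqref{I}, the imaginary part of \eqref{identity} shows that $\arg\sigma$ changes by less than $\eta/3$ from $s_0$ to $s_1$. So a crosscut that starts at $\arg y=\theta$ cannot end on the rays $\arg y=\theta\pm\beta$.

(a) Let $\theta=\arg x$, $\sigma(s)=Y(e^{-\mu s+i\theta})$ and $\rho>\max(L,4R)$. The curve is radial until it enters $\Sigma$ at the time $s_0$ with $e^{-\mu s_0}=\rho$. If it never leaves $\Sigma$, we are done. Otherwise let $s_1$ be the first exit time. The exit is not through the rays, nor through the outer arc, where $Z$ points inward. Hence $|\sigma(s_1)|=\rho_1$. The real part of \eqref{identity} gives $\log\rho_1+\mu s_1>-\eta/3$, so
\[
e^{-\mu s_1}<(1+\eta)e^{\eta/3}R<(1+3\eta)R.
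\]
Thus $Y(x)=\sigma(s)$ for some $s<s_1$, which proves (a).

(b) If the claim fails, some piece $\sigma$ of the pseudo-streamline runs from $|y|=\rho_1$ to $|y|=\rho_2$ through the open annulus between these circles. Let $\theta$ be the argument of its initial point and let $\rho=\rho_2$. The first exit from $\Sigma$ is not through the rays, so it is on $|y|=\rho_2$. Using $|\dot\sigma|^2=\Re(V\overline{\dot\sigma})-\mu\Re(\sigma\overline{\dot\sigma})$ and $\log(\rho_2/\rho_1)\ge\eta/3$, we find
\[
0\le\int_{s_0}^{s_1}\frac{|\dot\sigma|^2}{|\sigma|^2}\,ds=\Re I-\mu\log\frac{\rho_2}{\rho_1}<0,
\]
a contradiction.
\end{proof}

For $V=V_\eps[\Omega]$ with $\Omega\in\M$, summing \eqref{Vbound} over dyadic annuli gives $D(R)\lesssim AR^{-\alpha/2}$ for $R\ge1$. We fix the smallness of $A$ so that $D(1)\le\mu/40$. Then for each $\eta\in(0,1]$ there is $R_\eta\geq1$, with $R_1=1$, such that
\begin{equation}\label{Reta}
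\text{(a) and (b) hold for all }R\ge R_\eta,\ \Omega\in\M\text{ and }0<\eps\le\tfrac12.
\end{equation}

\section{Existence of regularized solutions}\label{s:exist}

\subsection{Fixed point}

Fix $\eps$. For $\Omega\in\M$ let $T\Omega=Y_\#\omega_0$, where $Y$ is defined by $V_\eps[\Omega]$. Lemma \ref{l:key}(a) with $\eta=1$ gives
\[
|T\Omega|(B_R)\le|\omega_0|(B_{4R})\le16mR^{2-\alpha}\qquad(R\ge1),
\]
so $T$ maps $\M$ into itself. If $\Omega_l\to\Omega$ in $\M$, then $V_\eps[\Omega_l]\to V_\eps[\Omega]$ in $C^1$ by Lemma \ref{l:vel}. The corresponding maps $Y_l$ converge to $Y$ pointwise, and they all equal the identity outside $B_L$. By dominated convergence $T\Omega_l\to T\Omega$. The Schauder--Tychonoff theorem now gives a fixed point.

Take $\eps_n\to0$, with fixed points $\Omega_n$ and associated $V_n$, $Y_n$. By \eqref{transport},
\begin{equation}\label{approx}
\int(\gamma\phi+\mu y\cdot\nabla\phi)\,d\Omega_n=\int V_n\cdot\nabla\phi\,d\Omega_n\qquad(\phi\in C_c^1).
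\end{equation}
Passing to a subsequence, we have $\Omega_n\to\Omega\in\M$ and $|\Omega_n|\to\nu$ vaguely, for some Radon measure $\nu$. From now on $\Omega$ denotes this limit, and $U=U_0[\Omega]$. If $g\ge0$, then $\Omega\ge0$.

\subsection{Behaviour at infinity}

Let $\phi\in C_c^\infty(B)$. By \eqref{dR}, \eqref{approx} and Lemma \ref{l:cut} with $F=\nabla\phi_R$,
\[
\Big|R\frac d{dR}\int\phi\,d\Omega_n^R\Big|\lesssim\|\phi\|_{C^2}R^{-\alpha/2}\qquad(R\ge1).
\]
For fixed $n$ the measure $\Omega_n-\omega_0$ is finite, so $\Omega_n^R\to\omega_0$ as $R\to\infty$. Integrating from $R$ to $\infty$ gives
\begin{equation}\label{rate}
\Big|\int\phi\,d\Omega_n^R-\int\phi\,d\omega_0\Big|\lesssim\|\phi\|_{C^2}R^{-\alpha/2}\qquad(R\ge1).
\end{equation}
The same bound holds for $\Omega$. Rescaling the test function, we conclude that $\Omega^R\to\omega_0$ vaguely as $R\to\infty$. Together with $\Omega\in\M$, this is part 2 of Theorem \ref{t1}.

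\section{Local energy}\label{s:energy}

\subsection{An identity on the disc}

For a finite measure $\Theta$ and $0<\lambda\le1$ let
\[
E_\lambda(\Theta)=\iint(G_1-G_\lambda)(x-x')\,d\Theta\,d\Theta=\frac1{2\pi}\int_\lambda^1\iint b_s(x-x')\,d\Theta\,d\Theta\,\frac{ds}s.
\]
Since $\hat b\ge0$, the inner double integral is nonnegative. So $E_\lambda$ increases to a limit $E_0$ as $\lambda\searrow0$. In Fourier variables $E_0(\Theta)$ is a constant times $\int|\hat\Theta(\zeta)|^2\int_0^1s\,\hat b(s\zeta)\,ds\,d\zeta$, and the weight is comparable to $(1+|\zeta|^2)^{-1}$. Thus $E_0^{1/2}$ is a Hilbert norm equivalent to that of $H^{-1}(\R^2)$.

Write $h=|1-|x||$ and $h'=|1-|x'||$. For $x\in\overline B$ and $x'\in B$ define
\[
\Gamma(x,x')=\frac1{2\pi}\log|1-x\overline{x'}|,\qquad P(x,x')=\Re\frac{1+x\overline{x'}}{1-x\overline{x'}},
\]
and note that $|1-x\overline{x'}|\ge\max(h,h')$. Put
\[
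J(\Theta)=\int_{B_2}h^{-3/4}\,d|\Theta|,\qquad Q(\Theta)=\iint_{B\times B}\Big(\frac\mu{4\pi}P+\gamma G_1(x-x')-\gamma\Gamma\Big)d\Theta\,d\Theta.
\]
The kernel of $Q$ is continuous on $B\times B$ and is $O((hh')^{-1/2})$.

\begin{lemma}\label{l:disc}
Let $0<\eps<\frac12$ and $J(\Theta)\le J_0$. Suppose that
\begin{equation}\label{disceq}
\gamma\int\phi\,d\Theta=\int\big(\tau K_\eps*(\one_{B_2}\Theta)+W_0-\mu x\big)\cdot\nabla\phi\,d\Theta\qquad(\phi\in C_c^1(B)),
\end{equation}
where $\tau$ is a constant and $|\tau|+\|W_0\|_{C^1(B)}\le\delta$. Then $\Theta'=\one_{B_{1-\eps}}\Theta$ satisfies
\[
\gamma E_\eps(\Theta')+\frac\mu{4\pi}\iint b_\eps(x-x')\,d\Theta'\,d\Theta'=Q(\Theta')+O(\delta+\eps^{1/4}),
\]
with a constant depending only on $\mu$ and $J_0$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $J_0$. Define
\[
\psi(x)=\int\big(G_\eps(x-x')-\Gamma(x,x')\big)\,d\Theta'(x').
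\]
This function is smooth on $\overline B$. It vanishes on $\partial B$, where $|1-x\overline{x'}|=|x-x'|\ge\eps$. Hence we may use $\one_B\psi$ in \eqref{disceq}: cutting it off in $\{h<\lambda\}$ causes an error bounded by a multiple of $|\Theta|(B\cap\{h<\lambda\})$, which tends to $0$ with $\lambda$. Since $\nabla^\perp\psi\cdot\nabla\psi=0$, we get
\begin{equation}\label{tested}
\gamma\int_B\psi\,d\Theta=\int_B(W-\mu x)\cdot\nabla\psi\,d\Theta,
\end{equation}
where
\[
W=W_0+\tau\nabla^\perp\!\int\Gamma(\cdot,x')\,d\Theta'(x')+\tau K_\eps*(\one_{B_2\setminus B_{1-\eps}}\Theta).
\]
For $x\in B$, the kernels in the last two terms are $O((h+h'+\eps)^{-1})$, and their gradients are $O((h+h'+\eps)^{-2})$. For $\Gamma$ this is because $h'\ge\eps$. For $K_\eps$ it is because $h+h'\le|x-x'|+2\eps$ when $|x'|\ge1-\eps$. Using $J(\Theta)\le J_0$ we obtain
\begin{equation}\label{W}
|W|\lesssim\delta(h+\eps)^{-1/4},\qquad|\nabla W|\lesssim\delta(h+\eps)^{-5/4}\qquad\text{in }B.
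\end{equation}

\emph{Boundary layer.} The set $B\setminus B_{1-\eps}$ has $|\Theta|$-measure $O(\eps^{3/4})$. For $x$ in it and $x'\in B_{1-\eps}$, both $\nabla G_\eps(x-x')$ and $\nabla_x\Gamma$ are $O(1/h')$, and $h'\ge\eps$. So $|\nabla\psi|\lesssim\eps^{-1/4}$ and $|\psi|\lesssim\eps^{3/4}$ there. By \eqref{W}, replacing $\Theta$ with $\Theta'$ in \eqref{tested} causes an error $O((1+\delta)\eps^{1/4})$.

\emph{The term with $W$.} Symmetrizing,
\[
\int W\cdot\nabla\psi\,d\Theta'=\iint\Big(\tfrac12(W(x)-W(x'))\cdot\nabla G_\eps(x-x')-W(x)\cdot\nabla_x\Gamma\Big)d\Theta'\,d\Theta'.
\]
We claim that the integrand is $O(\delta(hh')^{-3/4})$. Its second term is $O(\delta h^{-1/4}/\max(h,h'))$, which suffices. For the first term we may assume $h\le h'$. If $h'\le2h$, the gradient bound in \eqref{W} along the segment from $x$ to $x'$ gives $O(\delta h^{-5/4})$. If $h'>2h$, then $|x-x'|\ge h'/2$, and we get $O(\delta h^{-1/4}/h')$. This proves the claim, so the whole term is $O(\delta)$.

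\emph{The term with $\mu x$.} We have $y\cdot\nabla G_\eps(y)=(1-b_\eps(y))/2\pi$ and $-x\cdot\nabla_x\Gamma=(P-1)/4\pi$. Symmetrizing again,
\[
\int x\cdot\nabla\psi\,d\Theta'=\frac1{4\pi}\iint\big(P-b_\eps(x-x')\big)\,d\Theta'\,d\Theta'.
\]
Finally $\int\psi\,d\Theta'=-E_\eps(\Theta')+\iint(G_1-\Gamma)\,d\Theta'\,d\Theta'$. Inserting these results in \eqref{tested} proves the lemma.
\end{proof}

\subsection{Passage to the limit}

We use the following observation. Suppose that $\Theta_l\to\Theta$ vaguely in $B$ and $\int_Bh^{-3/4}d|\Theta_l|\le J_0$. Then $\Theta$ obeys the same bound, and
\begin{equation}\label{conv}
\iint_{B\times B}\kappa\,d\Theta_l\,d\Theta_l\to\iint_{B\times B}\kappa\,d\Theta\,d\Theta
\end{equation}
for every continuous $\kappa=O((hh')^{-1/2})$ on $B\times B$. Indeed, the region $\min(h,h')<\lambda$ contributes only $O(\lambda^{1/4})$. For the same reason $\one_B\Theta_l\to\one_B\Theta$ vaguely in $\R^2$.

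\begin{lemma}\label{l:energy}
$\Omega\in H^{-1}_\loc$, and $\Omega^R\to\omega_0$ in $H^{-1}_\loc$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Let $R\ge1$. We have $\int_R^{2R}|1-|y|/r|^{-3/4}dr\lesssim R$ uniformly in $y$. Hence the average of $J(\Omega_n^r)$ over $r\in[R,2R]$ is $O(R^{\alpha-2}|\Omega_n|(B_{4R}))=O(1)$. Choose $r_n\in[R,2R]$ with $J(\Omega_n^{r_n})\lesssim1$. Along a subsequence $r_n\to r$, and then $\Theta_n=\Omega_n^{r_n}\to\Omega^r$.

For large $n$ we have $V_n=U_{\eps_n}[\Omega_n]$ on $B_{r_n}$. So by \eqref{approx} and \eqref{split}, $\Theta_n$ satisfies \eqref{disceq} with $\eps=\eps_n/r_n$, $\tau=r_n^{-\alpha}$ and $\delta\lesssim R^{-\alpha/2}$. In the conclusion of Lemma \ref{l:disc} we drop the nonnegative term with $b_\eps$, and use $E_\lambda\le E_\eps$ for fixed $\lambda>\eps$. We let $n\to\infty$, using \eqref{conv}, and then $\lambda\searrow0$. The result is that for every $R\ge1$ there is $r\in[R,2R]$ with
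\begin{equation}\label{eineq}
\int_Bh^{-3/4}d|\Omega^r|\lesssim1,\qquad\gamma E_0(\one_B\Omega^r)\le Q(\Omega^r)+O(R^{-\alpha/2}).
\end{equation}
This proves $\Omega\in H^{-1}_\loc$.

The measure $\omega_0$ satisfies \eqref{disceq} with $\tau=0$ and $W_0=0$, and $J(\omega_0)<\infty$. Also
\[
\iint_{B\times B}b_s(x-x')\,d|\omega_0|\,d|\omega_0|\lesssim s^{\min(1,2-\alpha)}\qquad(0<s\le1).
\]
So we may let $\eps\searrow0$ in Lemma \ref{l:disc} by dominated convergence, which gives the equality
\begin{equation}\label{eeq}
\gamma E_0(\one_B\omega_0)=Q(\omega_0).
\end{equation}

Now let $R_l\to\infty$ and $\rho\ge1$, and choose $r_l\in[\rho R_l,2\rho R_l]$ as in \eqref{eineq}. Since $\Omega^{r_l}\to\omega_0$ vaguely, \eqref{conv}, \eqref{eineq} and \eqref{eeq} give
\[
\limsup_{l\to\infty}E_0(\one_B\Omega^{r_l})\le E_0(\one_B\omega_0).
\]
Thus $\one_B\Omega^{r_l}\to\one_B\omega_0$ weakly in a Hilbert space, with convergence of norms, and hence strongly in $H^{-1}$. Dilating by $r_l/R_l\in[\rho,2\rho]$ shows that $\Omega^{R_l}\to\omega_0$ in $H^{-1}_\loc(B_\rho)$. As $\rho$ is arbitrary, the lemma follows.
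\end{proof}

Let $w$ be divergence-free and let $\zeta\in C_c^\infty$ equal $1$ on $B_{2\rho}$. Then $w-K*(\zeta\,\curl w)$ is harmonic in $B_{2\rho}$, so
\begin{equation}\label{elliptic}
\|w\|_{L^2(B_\rho)}\le C_{\rho,\zeta}\big(\|\zeta\,\curl w\|_{H^{-1}}+\|w\|_{L^1(B_{2\rho})}\big).
\end{equation}
Therefore $U\in L^2_\loc$. Moreover $\Omega$ has no atoms, because points have zero $H^1$-capacity in the plane.

\section{Euler solution}\label{s:euler}

\subsection{Weak solution}

Let $\phi\in C_c^\infty$. For large $n$, \eqref{sym} shows that the right-hand side of \eqref{approx} is $\iint H^{\eps_n}_{\nabla\phi}\,d\Omega_n\,d\Omega_n$. Only the diagonal can obstruct the passage to the limit. Consider the locally bounded matrix-valued measures
\[
\Lambda_n=\tfrac12(y-y')\otimes K_{\eps_n}(y-y')\,\Omega_n\otimes\Omega_n
\]
on $\R^2\times\R^2$. A subsequence converges vaguely to some $\Lambda$ with $|\Lambda|\lesssim\nu\otimes\nu$. Off the diagonal, $\Lambda=\frac12(y-y')\otimes K(y-y')\,\Omega\otimes\Omega$. On the diagonal, $\nu\otimes\nu$ is carried by the countably many points $(a,a)$ where $a$ is an atom of $\nu$. So there $\Lambda$ equals a locally summable series $\sum_a\Lambda_a\delta_{(a,a)}$.

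We have $\nabla\phi(y)-\nabla\phi(y')=M(y,y')(y-y')$, where $M=\int_0^1\nabla^2\phi(y'+s(y-y'))\,ds$ is continuous. The terms of $H^\eps_{\nabla\phi}$ containing $k$ are continuous, and the tails are uniformly small. Hence \eqref{approx} becomes in the limit
\begin{equation}\label{defect}
\int(\gamma\phi+\mu y\cdot\nabla\phi)\,d\Omega=\iint_{y\ne y'}H^0_{\nabla\phi}\,d\Omega\,d\Omega+\sum_a\nabla^2\phi(a):\Lambda_a.
\end{equation}
Fix an atom $a$ and apply \eqref{defect} to $\lambda^2\phi((y-a)/\lambda)$. As $\lambda\searrow0$, this function and its gradient tend to $0$ uniformly. Its Hessian stays bounded and tends to $0$ at every point other than $a$. By dominated convergence all terms vanish in the limit except $\nabla^2\phi(0):\Lambda_a$, which must therefore be zero. As $\phi$ is arbitrary, $\Lambda_a$ is antisymmetric. So the sum in \eqref{defect} vanishes for every $\phi$.

It remains to identify the double integral. Let $\tilde U$ and $\tilde\Omega$ be mollifications of $U$ and $\Omega$. Integration by parts gives
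\[
-\int\tilde U\otimes\tilde U:\nabla\nabla^\perp\phi\,dy=\int\nabla\phi\cdot\tilde U\,\tilde\Omega\,dy.
\]
After symmetrization, the right-hand side is the integral against $\Omega\otimes\Omega$ of a mollified version of $H^0_{\nabla\phi}$. As the mollification is removed, this kernel stays bounded, keeps the same tail bounds, and converges to $H^0_{\nabla\phi}$ off the diagonal. The diagonal is a null set, since $\Omega$ has no atoms. The left-hand side converges because $U\in L^2_\loc$. This proves \eqref{profile}, so \eqref{ansatz} is a weak solution.

\subsection{Convergence to initial data}\label{s:init}

A change of variables gives $U^R=U_0[\Omega^R]+c(R)$ for $R\ge1$, where $c(R)=0$ if $\alpha>1$ and
\[
c(R)=R^{\alpha-1}\int(K_R-K_1)(-y)\,d\Omega(y)\qquad\text{if }\alpha\le1.
\]
By Lemma \ref{l:vel}, Lemma \ref{l:energy} and \eqref{elliptic}, $U_0[\Omega^R]\to U_0[\omega_0]$ in $L^2_\loc$ as $R\to\infty$.

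To find the behaviour of $c(R)$, note that $\partial_sK_s(-y)=s^{-2}p(y/s)$, where $p=-(y\cdot\nabla b)K\in C_c^\infty(B)$. So for $\alpha\le1$, by \eqref{rate},
\[
c(R)=R^{\alpha-1}\int_1^Rs^{-\alpha}\int p\,d\Omega^s\,ds=R^{\alpha-1}\int_1^Rs^{-\alpha}\Big(\int p\,d\omega_0+O(s^{-\alpha/2})\Big)ds.
\]
If $\alpha<1$, this converges as $R\to\infty$. If $\alpha=1$, then
\[
\int p\,d\omega_0=-\frac i{2\pi}\int_0^\infty\partial_rb\,dr\int_\T e^{i\theta}g(d\theta)=\xi,
\]
and $c(R)-\xi\log R$ converges.

In all cases $U^R-\xi\log R$ has a limit $\tilde v_0$ in $L^2_\loc$. This limit is divergence-free with curl $\omega_0$. It satisfies \eqref{hom}, because $U^{R\lambda}=(U^R)^\lambda$. So $\tilde v_0$ is an initial velocity for $g$. Setting $R=t^{-\mu}$ gives part 1 of Theorem \ref{t1}, with $\tilde v_0$ in place of $v_0$.

\subsection{Integrable vorticity}

Let $\omega_0\in L^q_\loc$. If $q>1$, put $\Xi(s)=|s|^q$. If $q=1$, the de la Vall\'ee-Poussin criterion gives an even, strictly convex, superlinear $\Xi$ with $\Xi(0)=0$ and $\Xi(\omega_0)\in L^1(B)$. By homogeneity $\Xi(\omega_0)\in L^1_\loc$.

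Since $Y_n$ is injective and preserves area, $\Omega_n$ is the function equal to $\omega_0\circ Y_n^{-1}$ on the range of $Y_n$ and to $0$ elsewhere. So \eqref{Reta} and Lemma \ref{l:key}(a) give
\[
\int_{B_\rho}\Xi(\Omega_n^R)\le\int_{B_{(1+3\eta)\rho}}\Xi(\omega_0)\qquad\text{if }\rho R\ge R_\eta.
\]
By weak compactness and lower semicontinuity, $\Omega\in L^q_\loc$ and $\Omega^R$ satisfies the same inequality. As $R\to\infty$ we therefore have $\Omega^R\rightharpoonup\omega_0$ in $L^q(B_\rho)$ and $\limsup\int_{B_\rho}\Xi(\Omega^R)\le\int_{B_\rho}\Xi(\omega_0)$.

For $q>1$ this implies strong convergence. For $q=1$ we argue as in \cite{Vi}. By lower semicontinuity, the nonnegative function $\Xi(\Omega^R)+\Xi(\omega_0)-2\Xi(\frac12(\Omega^R+\omega_0))$ tends to $0$ in $L^1(B_\rho)$. Strict convexity gives $\Omega^R\to\omega_0$ in measure, and equi-integrability gives convergence in $L^1(B_\rho)$. Continuity for $t>0$ is continuity of dilations. This proves part 3.

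\section{Initial data variety}\label{s:variety}

So far $g$ was small. If $v$ is a self-similar weak solution, so is $\lambda v(x,\lambda t)$ for any $\lambda>0$, and this replaces $g$ by $\lambda g$. All conclusions are preserved, with $\tilde v_0$ replaced by an initial velocity for $\lambda g$. Hence they hold for every $g$.

If $\mu\ne1$, then $\tilde v_0=v_0$ by uniqueness. If $\mu=1$, then $\tilde v_0=v_0+c$ for a constant $c$. In this case we pass to the solution $v(x+ct,t)-c$, which is self-similar with profile $U(y+c)-c$ and has the required limit $v_0$. This proves Theorem \ref{t1}.

Both operations merely dilate or translate the profile and multiply it by a constant, and they preserve the conclusions of Theorem \ref{t2}. So we may again assume that $g$ is small.

\section{Vortex sheets}\label{s:sheets}

Let $g$ be as in Theorem \ref{t2} and put $z_{j,n}(r)=Y_n(re^{i\theta_j})$. Then \eqref{sheet} holds with $\Omega_n$ and $z_{j,n}$ in place of $\Omega$ and $z_j$. We show that these curves converge. Constants may now depend on $g$.

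\subsection{Far field}

We claim that
\begin{equation}\label{far}
z_{j,n}(r)/r\to e^{i\theta_j}\quad\text{as }r\to\infty,\text{ uniformly in }n.
\end{equation}
Lemma \ref{l:key}(a) and \eqref{Reta} give the convergence of the argument and the lower bound for the modulus.

For the upper bound fix $\lambda>1$. Suppose that $|z_{j,n}(r)|>(1+3\eta)R$, where $R=\lambda r\ge R_\eta$. By Lemma \ref{l:key}(b), $|z_{j,n}(r')|>R$ for all $r'\ge r$. By part (a), all $N$ curves lie outside $B_R$ for parameters at least $(1+3\eta)R$. Therefore
\[
R^{\alpha-2}|\Omega_n|(B_R)\le m(1+3\eta)^{2-\alpha}-|c_j|\,\frac{1-\lambda^{\alpha-2}}{2-\alpha}.
\]
For small $\eta$ the right-hand side is less than $m$. But \eqref{rate} implies $\liminf_{R\to\infty}\inf_nR^{\alpha-2}|\Omega_n|(B_R)\ge m$. So the supposition fails for all large $r$, uniformly in $n$. Letting $\eta\searrow0$ and $\lambda\searrow1$ proves \eqref{far}.

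Combining \eqref{far} with Lemma \ref{l:key}(b) for $\eta=1$, we see that $z_{j,n}$ is bounded on every interval $(0,r]$, uniformly in $n$.

\subsection{Rectifiability}

Fix $j$. The functions $\ell_n(r)=\operatorname{diam}z_{j,n}((0,r])$ are nondecreasing and locally uniformly bounded. By Helly's theorem a subsequence converges pointwise to some $\ell$. Let $r_j=\inf\{r:\ell(r)>0\}$, which is finite by \eqref{far}. If $r_j>0$, we pass to a further subsequence along which $z_{j,n}(r_j/2)$ converges. Then $z_{j,n}$ tends to a constant on $(0,r_j)$.

Now let $r_j<r'<r''$. There is $\varrho>0$ such that $\ell_n(r')>4\varrho$ for all large $n$. Consider the pseudo-streamline $\sigma(s)=z_{j,n}(e^{-\mu s})$ of $Z_n=V_n-\mu y$, at a time $s_0$ with $e^{-\mu s_0}\in[r',r'']$. It leaves the closed disc of radius $2\varrho$ about $\sigma(s_0)$ in both time directions: backward because it comes from infinity, and forward because $\ell_n(r')>4\varrho$.

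By \eqref{Vbound}, $Z_n$ and $\curl Z_n=\curl V_n$ are bounded in $L^1$ of this disc, uniformly in $n$ and $s_0$. So there is a concentric disc $\Sigma$, of radius between $\varrho$ and $2\varrho$, with
\[
\int_\Sigma|\curl Z_n|+\int_{\partial\Sigma}|Z_n|\le C_1,
\]
where $C_1$ is independent of $n$ and $s_0$. Let $(s_-,s_+)\ni s_0$ be the maximal time interval on which $\sigma$ stays in $\Sigma$. This piece of $\sigma$ is a crosscut, so \eqref{stokes} gives
\[
\int_{s_-}^{s_+}|\dot\sigma|^2\,ds=\int_{\sigma|[s_-,s_+]}Z_n\cdot dy\le C_1.
\]
The curve covers a distance at least $\varrho$ between $s_0$ and $s_+$. By the Cauchy--Schwarz inequality, $s_+-s_0\ge\varrho^2/C_1$. Hence
\[
\int_{s_0}^{s_0+\varrho^2/C_1}|\dot\sigma|^2\,ds\le C_1\qquad\text{whenever }e^{-\mu s_0}\in[r',r''].
\]
Finitely many such intervals cover the range in question, so $z_{j,n}$ is bounded in $H^1(r',r'')$.

A diagonal subsequence therefore converges locally uniformly on $(r_j,\infty)$, for each $j$. The limit $z_j$ is in $H^1_\loc(r_j,\infty)$, and $z_j(r)/r\to e^{i\theta_j}$ by \eqref{far}. By \eqref{far} again, only a bounded range of $r$ contributes to \eqref{sheet} for a given $\phi$, uniformly in $n$. Dominated convergence gives \eqref{sheet} for $\Omega$.

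Finally, suppose that all $c_j$ have the same sign. If some $z_j$ were constant on an interval, then $\Omega$ would have an atom, which was excluded in Section \ref{s:energy}. In particular $r_j=0$. This proves Theorem \ref{t2}.

\end{document}
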